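\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\h}{\mathrm{ht}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bz}{\mathbf{z}}

\begin{document}

\title{Universal Aronszajn Trees and the Continuum Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using generalized promises, we define a totally proper forcing which embeds a given Aronszajn tree into a free Suslin tree. By iterating it, we show that \textsf{GCH} is consistent with the existence of an Aronszajn tree which contains an isomorphic copy of every Aronszajn tree. So, contrary to an assertion in the literature, \textsf{CH} does not rule out a universal Aronszajn tree. We also prove that the copies cannot be required to be downwards closed, and that the theorem does not lift to double successors: if $2^\mu=\mu^+$, then there is no universal $\mu^{++}$-Aronszajn tree, even with respect to strictly increasing maps.
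\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the effect of the continuum hypothesis on the existence of universal Aronszajn trees. For trees $T$ and $U$, write $T\le U$ if there is a strictly increasing map from $T$ into $U$. A $\kappa$-Aronszajn tree $U$ is \emph{universal} if $T\le U$ for all $\kappa$-Aronszajn trees $T$. The same notion makes sense for \emph{wide} $\kappa$-Aronszajn trees, whose levels may have size $\kappa$. The search for universal trees goes back to Mekler and V\"a\"an\"anen \cite{MV}, and is motivated by the use of trees as clocks in transfinite games.

There is no universal Aronszajn tree if $V=L$ (\cite{TV}) or if $\textsf{MA}_{\omega_1}$ holds (\cite{To}, \cite{DS}). Under \textsf{CH}, the least size of a $\le$-cofinal family of Aronszajn trees can be any regular cardinal from $\omega_2$ to $2^{\omega_1}$ (\cite{MV}). Two positive results are close to ours. Abraham and Shelah \cite{AS1} obtained a model of \textsf{GCH} with an Aronszajn tree into which every Aronszajn tree embeds on a club of levels. Such an embedding does not yield $T\le U$. Ben-Neria, Kivim\"aki, Magidor, and V\"a\"an\"anen \cite{BKMV} used a weakly compact cardinal to force a universal wide $\kappa$-Aronszajn tree, and left open whether a tree with small levels can play the same role.

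The theorem of \cite{BKMV} requires $2^{<\kappa}>\kappa$, because Kurepa's tree $\sigma T$ of increasing sequences from $T$ satisfies $\sigma T\not\le T$. D\v zamonja and Shelah \cite[Section 2]{DS} assert that, for the same reason, \textsf{CH} excludes a universal Aronszajn tree. But $\sigma T$ has uncountable levels, so that argument applies only to wide trees. We show that the assertion itself is not provable.

\begin{maintheorem}
If \textsf{ZFC} is consistent, then so is $\textsf{ZFC}+\textsf{GCH}$ together with the existence of an Aronszajn tree $U$ such that every Aronszajn tree is isomorphic to a subset of $U$ with the induced order.
\end{maintheorem}

This theorem is sharp in two ways. In \textsf{ZFC}, no normal Aronszajn tree contains downwards closed copies of all normal Aronszajn trees. And if $2^\mu=\mu^+$, then no $\mu^{++}$-Aronszajn tree is universal. In particular, under \textsf{CH} the question of \cite{BKMV} has a negative answer at $\omega_2$.

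Our method is that of Krueger \cite{Kr}, who adds finitely splitting subtrees by countable approximations constrained by generalized promises. Promises are due to Shelah \cite[Chapter V]{Sh}, following Jensen, and the generalized form originates with Abraham and Shelah \cite{AS2}. We take three things from \cite{Kr}: the use of all possible values of a name for a promise, the device of fulfilling a new promise along a comb which splits only two ways at a time, and the iteration theorem which keeps a tree Aronszajn.

The tree $U$ will contain $\omega_2$ many independent free Suslin trees, and each step of an iteration embeds a tree $T$ into one of them, say $S$. The main difficulty is that $T$ may contain a copy of $S$ which splits later than $S$ does. When building a master condition, we must therefore avoid sending a branch $x$ to a branch $y$ from which $x$ can be computed, even with the help of the other Suslin trees. A requirement in this spirit appears in \cite{BKMV}, where the large levels supply fresh generic branches. With countable levels we need an analysis of dependence between branches, which occupies Sections 3 and 4. A second difficulty is that a universal tree refutes club guessing, so the usual iteration theorem for $(<\!\omega_1)$-proper forcings is not available. We use a theorem of Eisworth and Nyikos \cite{EN} instead.

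\bigskip

\emph{Background.} For a tree $X$, we write $X_\alpha$ for level $\alpha$, $X\res\alpha$ for the nodes of height less than $\alpha$, and $x\res\alpha$ for the predecessor of $x$ on level $\alpha$. The last notation is also applied to tuples and sets. The \emph{cone} $X(s)$ is the set of nodes comparable with $s$, and $\otimes$ is the level-by-level product. A \emph{homomorphism} is a strictly increasing level preserving map. If $T\le U$, then there is a homomorphism from $T$ to $U$. An \emph{embedding} is a map $f$ such that $x\le y$ iff $f(x)\le f(y)$.

An \emph{$\omega_1$-tree} has height $\omega_1$ and countable levels, and may have cofinal branches. Its \emph{pruned part} is the set of nodes with uncountably many extensions. A \emph{normal} tree is a downwards closed $\omega_1$-tree $X\subseteq{}^{<\omega_1}\omega$ in which every node has uncountably many extensions, two of them incomparable. For a limit ordinal $\delta$, let $\overline X_\delta$ be the set of $x\in{}^\delta\omega$ all of whose proper initial segments are in $X$. For distinct sequences of the same length, $\Delta(x,x')$ is the first place where they differ.

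Every Aronszajn tree embeds into a normal Aronszajn tree. To see this, pass to the tree of bounded downwards closed chains, and then attach a copy of a fixed normal Aronszajn tree above each node. The following facts are standard.

\begin{lemma}\label{basic}
Let $X$ and $Y$ be finite products of cones of normal trees.
\begin{enumerate}
\item[(a)] $X$ is Suslin iff every dense open subset of $X$ contains a level. If $X$ is Suslin, then every uncountable downwards closed subset of $X$ contains a cone.
\item[(b)] If $X$ is Suslin, then it is c.c.c.\ and adds no countable sequences of ordinals. If $\dot A$ is an $X$-name for a subset of $Y$, then for club many $\gamma$ every node of $X_\gamma$ decides $\dot A\cap(Y\res\gamma)$.
\item[(c)] If $X\otimes Y$ is Suslin, then $X$ forces that $Y$ is Suslin.
\end{enumerate}
\end{lemma}

A \emph{suitable model} is a countable elementary substructure of some large $H(\theta)$ containing the objects under discussion. A \emph{total master condition} for $N$ is a condition which extends a member of $D\cap N$ for every dense open $D\in N$. A forcing is \emph{totally proper} if it is proper and adds no reals.

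\section{Obstructions to Universality}

The results of this section are not needed for the Main Theorem, but they mark its limits. Both constructions use nodes which describe nodes of a given tree, with a delay in the first case and in advance in the second. This idea comes from Todor\v cevi\'c's shift of a tree \cite{To}. For $\lambda=\omega$, the hypothesis of the first proposition is a variant of the principle $\mho$ (see \cite{Mo}).

\begin{proposition}\label{guess}
Suppose that $\lambda^{<\lambda}=\lambda\ge\omega$ and $\kappa=\lambda^+$. For each $\delta<\kappa$ of cofinality $\lambda$, let $c_\delta:\lambda\to\delta$ be increasing, continuous, and cofinal with $c_\delta(0)=0$, and let $K_\delta\subseteq{}^\lambda\lambda$ have size at most $\lambda$. Assume that for every club $E\subseteq\kappa$ there are $\delta$ and $k\in K_\delta$ such that $k$ maps
$$
\{i<\lambda: E\cap(c_\delta(i),c_\delta(i+1)]\ne\emptyset\}
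$$
onto $\lambda$. Then there is no universal $\kappa$-Aronszajn tree.
\end{proposition}

\begin{proof}
Let $U$ be a $\kappa$-Aronszajn tree, and enumerate $U_\delta$ as $\{y^\delta_j:j<\lambda\}$. For $k\in K_\delta$, define a sequence $x_{\delta,k}$ of length $\delta$ by
$$
x_{\delta,k}(\eta)=(i,\,y^\delta_{k(i)}\res\eta)\quad\text{when } c_\delta(i)\le\eta<c_\delta(i+1).
$$
Let $T$ be the tree of all initial segments of these sequences. A proper initial segment of length $\gamma$ is determined by fewer than $\lambda$ ordinals below $\gamma$ and fewer than $\lambda$ nodes of $U_\gamma$. So the levels of $T$ have size at most $\lambda$. Along a cofinal branch of $T$ the index $i$ would be eventually constant, giving a cofinal branch of $U$. So $T$ is $\kappa$-Aronszajn.

Suppose that $f:T\to U$ is a homomorphism. For $t\in T$, $i<\lambda$, and $u\in U$ of greater height than $t$, let $t*_iu$ be $t$ followed by $\langle(i,u\res\eta):\h(t)\le\eta<\h(u)\rangle$. Let $A_{t,i}$ be the set of $u$ such that $t*_iu\in T$ and $f(t*_iu)=u$. Then $A_{t,i}$ is a chain. For if $u,u'\in A_{t,i}$ and $\zeta$ is least with $u\res\zeta\ne u'\res\zeta$, then $t*_iu$ and $t*_iu'$ have the same restriction to $\zeta$, and $f$ sends it to both $u\res\zeta$ and $u'\res\zeta$.

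So there is a club $E$ such that $A_{t,i}\subseteq U\res\beta$ whenever $\h(t)<\beta\in E$ and $i<\lambda$. Fix $\delta$ and $k$ for $E$, and let $f(x_{\delta,k})=y^\delta_j$. Choose $i$ with $k(i)=j$ for which there is some $\beta\in E\cap(c_\delta(i),c_\delta(i+1)]$. Then $y^\delta_j\res\beta\in A_{t,i}$ for $t=x_{\delta,k}\res c_\delta(i)$, which is a contradiction.
\end{proof}

\begin{corollary}
\begin{enumerate}
\item[(a)] If there is a club guessing ladder system on $\omega_1$, then there is no universal Aronszajn tree.
\item[(b)] If $\mu$ is infinite and $2^\mu=\mu^+$, then there is no universal $\mu^{++}$-Aronszajn tree.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), let $K_\delta$ consist of one function which takes every value infinitely often. For (b), we use a diagonalization due to Sierpi\'nski. Let $\lambda=\mu^+$ and enumerate ${}^\mu\lambda$ as $\{\varphi_\xi:\xi<\lambda\}$. For $i<\lambda$ choose $\psi_i\in{}^\mu\lambda$ which agrees somewhere with each $\varphi_\xi$ for $\xi<i$. Put $k_\eta(i)=\psi_i(\eta)$ and $K_\delta=\{k_\eta:\eta<\mu\}$.

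If $A\subseteq\lambda$ is unbounded, then some $k_\eta$ maps $A$ onto $\lambda$. Otherwise there is $\xi$ with $\varphi_\xi(\eta)\notin k_\eta[A]$ for all $\eta$, contradicting the choice of $\psi_i$ for $i\in A$ above $\xi$. So any limit point $\delta$ of $E$ with cofinality $\lambda$ is as required in Proposition \ref{guess}.
\end{proof}

\begin{proposition}
For every normal Aronszajn tree $U$, there is a normal Aronszajn tree which is not isomorphic to a downwards closed subtree of $U$.
\end{proposition}

\begin{proof}
For countable limit $\delta$ fix an increasing cofinal $c_\delta:\omega\to\delta$ with $c_\delta(0)=0$. We choose $d_u\in{}^\eta\omega$ for $u\in U_{\eta+1}$ so that:
\begin{enumerate}
\item if $u\subseteq v$, then $d_u$ and $d_v\res\eta$ differ in finitely many places;
\item if $\eta$ is a limit and $u,v\in U_{\eta+1}$ are distinct, then $d_u$ and $d_v$ differ cofinally often.
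\end{enumerate}
At successor stages append $0$. If $\eta$ is a limit, number the nodes of $U_{\eta+1}$. On $[c_\eta(n),c_\eta(n+1))$ let $d_u$ agree with $d_{u\res(c_\eta(n+1)+1)}$, except that its value at $c_\eta(n)$ is the number of $u$.

For limit $\delta$, let $U_\delta=\{y^\delta_j:j<\omega\}$. For $c_\delta(n)\le\eta<c_\delta(n+1)$ define
$$
x_\delta(\eta)=\big\langle\big(y^\delta_j\res(\eta+2),\ d_{y^\delta_j\res(c_\delta(n+1)+1)}(\eta)\big):j\le n\big\rangle.
$$
Let $T$ be the tree of initial segments of the $x_\delta$. Its levels are countable by (1), and it has no cofinal branch for the same reason as in Proposition \ref{guess}. It is isomorphic to a downwards closed subtree of a normal Aronszajn tree. So it suffices to show that no homomorphism $f:T\to U$ is injective.

By pressing down, there are $j$, $\xi$, and uncountably many $\delta$ with $f(x_\delta)=y^\delta_j$, with $c_\delta(j)=\xi$, and with the same $x_\delta\res(\xi+1)$. Two of these nodes $x_\delta$ and $x_{\delta'}$ are incomparable, and they first differ at some $\eta>\xi$. Then $y^\delta_j\res(\eta+1)=y^{\delta'}_j\res(\eta+1)$. This is read off from $x_\delta(\eta-1)$ if $\eta$ is a successor, and follows from (1) and (2) if $\eta$ is a limit. So $f$ identifies $x_\delta\res(\eta+1)$ and $x_{\delta'}\res(\eta+1)$.
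\end{proof}

\section{Free Families and Supports}

\begin{definition}[Free Families]
Consider a family of normal trees, regarded as pairwise disjoint. A \emph{derived tree} of the family is a product $X_0(s_0)\otimes\cdots\otimes X_{n-1}(s_{n-1})$, where the $X_i$ are members of the family, possibly repeated, and the $s_i\in X_i$ are distinct nodes of the same height. The family is \emph{free} if all of its derived trees are Suslin.
\end{definition}

Throughout Sections 3--8, $T$ is a normal Aronszajn tree and $\cF=\{S\}\cup\cR$ is a free family, where $S\notin\cR$ and $\cR\ne\emptyset$. Every node of every member of $\cF$ has infinitely many immediate successors. We regard $T$ as disjoint from these trees, but it may contain copies of them.

\begin{definition}[Systems]
A \emph{system} is a pair $(W,\Phi)$, where $W$ is an $\omega_1$-tree and $\Phi$ is a finite set of homomorphisms from $W$ into members of $\cF$, any two of which differ at all nodes of large enough height. The members of $\Phi$ are the \emph{generic coordinates}. They are divided into \emph{$S$-coordinates} and \emph{$\cR$-coordinates} according to their codomain. A \emph{$T$-coordinate} is a homomorphism from $W$ to $T$.

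A \emph{refinement} of $(W,\Phi)$ is a system $(W',\Phi')$ together with a homomorphism from $W'$ to $W$ along which the members of $\Phi$ pull back to members of $\Phi'$.
\end{definition}

We use the same symbol for a coordinate and its pullback. For $F\subseteq\Phi$, we let $F(w)$ denote the tuple $\langle\sigma(w):\sigma\in F\rangle$.

Suppose we are given an $\omega_1$-tree with finitely many homomorphisms into members of $\cF$. Choose a node of its pruned part at which they take as many distinct values as possible. On the cone of that node in the pruned part, any two of the maps are identical or eventually different. Identifying equal maps, we get a system. In particular, suppose that finitely many systems are given and $K$ is an uncountable downwards closed subset of the product of their trees, possibly with further factors from $\cF\cup\{T\}$. Then there is a common refinement of the systems which maps into $K$ and has the projections to the further factors among its coordinates. We call this construction \emph{amalgamation}.

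\begin{definition}[Supports]
A $T$-coordinate $x$ \emph{depends on} $F\subseteq\Phi$ if for club many $\gamma$ and all $w,w'\in W_\gamma$, $F(w)=F(w')$ implies $x(w)=x(w')$. Such an $F$ is a \emph{support} of $x$ if there is no refinement in which $x$ depends on fewer than $|F|$ generic coordinates. If there is no refinement in which $x$ depends on any set, then $x$ is \emph{unsupported}. We call $x$ \emph{settled} if it has a support or is unsupported.
\end{definition}

Depending on $F$, having support $F$, and being unsupported all pass to refinements. Any $T$-coordinate becomes settled in some refinement.

\begin{lemma}\label{supp}
Let $x$ be a $T$-coordinate of $(W,\Phi)$, and let $F,G\subseteq\Phi$.
\begin{enumerate}
\item[(a)] $x$ does not depend on $\emptyset$.
\item[(b)] If $x$ depends on both $F$ and $G$, then it depends on $F\cap G$ in some refinement. Hence a support of $x$ is unique, and is contained in any set on which $x$ depends in any refinement.
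\item[(c)] If $x$ depends on $F$, then for club many $\gamma$ we have $x(w)\ne x(w')$ whenever $w,w'\in W_\gamma$ and the tuples $F(w)$ and $F(w')$ are disjoint.
\item[(d)] Let $P$ be a derived tree whose factors are cones in the codomains of the members of $F$. For a generic branch $g$ of $P$, let $W[g]=\{w:F(w)\in g\}$. If some condition forces that $x[W[\dot g]]$ contains a cofinal branch of $T$, then $x$ depends on $F$ in some refinement.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) holds because $T$ is Aronszajn.

(b) The image of $W$ under $F\cup G$ has uncountable intersection with some derived tree, so it contains the cone of some tuple $a$. Let $W'$ be the preimage of that cone. If $w,w'\in W'$ have the same height above $a$ and agree on $F\cap G$, then some $w''\in W'$ agrees with $w$ on $F$ and with $w'$ on $G$. On club many levels this gives $x(w)=x(w'')=x(w')$.

(c) Fix $u,u'$ of the same height with $F(u)$ and $F(u')$ disjoint. Only countably many pairs $(w,w')\in W\otimes W$ above $(u,u')$ satisfy $x(w)=x(w')$. Otherwise amalgamation gives a system in which $x$ depends on two disjoint copies of $F$, contrary to (a) and (b). Now take the club of limit ordinals closed under the resulting bounds. Disjoint tuples of limit height have disjoint restrictions to some lower level.

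(d) Suppose that $a$ forces that $\dot b$ is such a branch. Let $W'$ be the set of $w$ such that some common extension of $a$ and $F(w)$ forces $x(w)\in\dot b$. Then $W'$ is uncountable and downwards closed. For club many limit $\gamma$ and all $w\in W'_\gamma$, the node $F(w)$ decides $\dot b\cap(T\res\gamma)$. So it determines all predecessors of $x(w)$, and hence $x(w)$ itself.
\end{proof}

\section{Triangular Systems and Generalized Promises}

We now identify the finite commitments $x_i\mapsto y_i$ which can safely be made while building a master condition, and the promises which are compatible with them.

\begin{definition}[Triangular Systems]
Consider a system with settled $T$-coordinates $x_0,\ldots,x_{n-1}$ and distinct $S$-coordinates $y_0,\ldots,y_{n-1}$. Write $\bz(w)=\langle(x_i(w),y_i(w)):i<n\rangle$. The system is \emph{triangular} if each $i<n$ satisfies at least one of:
\begin{enumerate}
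\item[(T1)] $x_i$ is unsupported;
\item[(T2)] the support of $x_i$ contains an $S$-coordinate other than $y_0,\ldots,y_{n-1}$;
\item[(T3)] the support of $x_i$ contains no $y_j$ with $j\ge i$.
\end{enumerate}
A downwards closed set $K\subseteq(T\otimes S)^n$ is \emph{large} if $\bz[W]\subseteq K$ for some triangular system $(W,\Phi)$.
\end{definition}

Here powers are taken level by level, and the empty power is the chain $\omega_1$. A refinement of a triangular system is triangular.

Clauses (1) and (2) of the next definition follow \cite[Definition 4.7]{Kr}. Clause (3) and the extra entries $h_j$ are new.

\begin{definition}[Generalized Promises]\label{promise}
A \emph{generalized promise} with base level $\beta$ is a function $\cU$ on $[\beta,\omega_1)$ such that, for some $l,m<\omega$:
\begin{enumerate}
\item each $\cU(\gamma)$ is a non-empty countable family of non-empty sets of injective tuples
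$$
v=(x_0,\ldots,x_{l-1},y_0,\ldots,y_{l-1},h_0,\ldots,h_{m-1})\in T_\gamma^l\times S_\gamma^{l+m};
$$
\item if $\beta\le\xi<\gamma$ and $Y\in\cU(\gamma)$, then $Y\res\xi\in\cU(\xi)$;
\item there is a system with settled $T$-coordinates $x_i$ and distinct $S$-coordinates $y_i$ and $h_j$ such that every tuple occurring in $\cU$ is the value of these coordinates at some node, and each $x_i$ is unsupported, or has some $h_j$ in its support, or has no $y_j$ with $j\ge i$ in its support.
\end{enumerate}
The \emph{matched part} of $v$ is $v^*=\langle(x_i,y_i):i<l\rangle$.
\end{definition}

Let $N$ be a suitable model and $\delta=N\cap\omega_1$. A \emph{$\delta$-matching} is a finite sequence $z$ of pairs in $\overline T_\delta\times\overline S_\delta$ in which no entry is repeated. It is \emph{good for $N$} if every downwards closed $K\in N$ which contains $z\res\xi$ for all $\xi<\delta$ is large. If $\cU\in N$ has base level $\beta$, a \emph{limit tuple} of $\cU$ is a tuple $v$ of sequences of length $\delta$ such that $v\res\xi\in\bigcup\cU(\xi)$ for all $\xi\in[\beta,\delta)$.

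\begin{definition}[Adequate Families]
A set $\cG$ of good $\delta$-matchings is \emph{adequate for $N$} if it contains the empty matching and, for every $z\in\cG$ of length $n$:
\begin{enumerate}
\item[(A1)] if $x\in\overline T_\delta$ and distinct $y^0,\ldots,y^{n+1}\in\overline S_\delta$ do not occur in $z$, then $z^\frown(x,y^k)\in\cG$ for some $k$;
\item[(A2)] if $v^0,\ldots,v^n$ are limit tuples of a generalized promise $\cU\in N$ which are pairwise disjoint and disjoint from $z$, then $z^\frown(v^k)^*\in\cG$ for some $k$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{adequate}
The set of all $\delta$-matchings which are good for $N$ is adequate for $N$.
\end{proposition}

\begin{proof}
The empty matching is good. Suppose that (A2) fails. For each $k\le n$ let $K_k\in N$ witness that $z^\frown(v^k)^*$ is not good. Fix in $N$ a system witnessing Definition \ref{promise}(3) for $\cU$. Fix $\xi<\delta$ such that the entries of $z,v^0,\ldots,v^n$ have distinct restrictions to $\xi$. Let $K$ be the tree of all $(u,u^0,\ldots,u^n)$ comparable with $(z,v^0,\ldots,v^n)\res\xi$ such that, for each $k$, $u^k$ is a value of the witnessing system and $u^\frown(u^k)^*\in K_k$.

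The projection of $K$ to $u$ is in $N$ and contains every proper restriction of $z$, so it is large. Amalgamate a triangular system for this projection with $K$ and with $n+1$ copies of the witnessing system. The result has settled $T$-coordinates $x_i$ and $x^k_i$, and pairwise distinct $S$-coordinates $y_i$, $y^k_i$, and $h^k_j$.

Say that $x_i$ \emph{spoils} $k$ if its support contains some $y^k_j$ and has all of its $S$-coordinates among $y_0,\ldots,y_{n-1},y^k_0,\ldots,y^k_{l-1}$. Each $x_i$ spoils at most one $k$, so some $k\le n$ is not spoiled. We claim that the pairs $(x_i,y_i)$, followed by the pairs $(x^k_i,y^k_i)$, form a triangular system. Each $x^k_i$ satisfies (T1), (T2), or (T3) by Definition \ref{promise}(3). If the support of $x_i$ contains some $y^k_j$, then (T2) holds since $k$ is not spoiled. Otherwise, the clause which $x_i$ satisfied before still holds. So $K_k$ is large, which is a contradiction.

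For (A1), form the analogous tree of tuples $(u,x,y^0,\ldots,y^{n+1})$, amalgamate, and refine so that $x$ is settled. Say that one of $x_0,\ldots,x_{n-1},x$ spoils $k$ if its support contains $y^k$ and has all of its $S$-coordinates among $y_0,\ldots,y_{n-1},y^k$. Some $k\le n+1$ is not spoiled. Appending $(x,y^k)$ then gives a triangular system, and we reach the same contradiction.
\end{proof}

\section{Partial Embeddings}

Let $I$ be the club consisting of $0$ and the infinite countable ordinals which are closed under addition. If $\xi<\gamma\in I$, then $[\xi,\gamma]$ has order type $\gamma+1$.

\begin{definition}[Partial Embeddings]
A \emph{partial embedding} with top level $\alpha\in I$ is an embedding $f:T\res(\alpha+1)\to S\res(\alpha+1)$.
\begin{itemize}
\item $f$ \emph{follows} a pair $(x,y)$ of sequences of length at least $\alpha$ if $f(x\res\alpha)=y\res\alpha$. It follows a sequence of pairs if it follows each of them.
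\item $f$ \emph{holds} $\langle(x_i,y_i):i<n\rangle$ if it follows this sequence and the $x_i\res\alpha$ are distinct.
\item $f$ \emph{fulfills} a generalized promise $\cU$ with base level at most $\alpha$ if, for every $Y\in\cU(\alpha)$ and every finite set $t$, there is $v\in Y$ disjoint from $t$ such that $f$ follows $v^*$.
\end{itemize}
\end{definition}

Embeddings never lower heights, so $f[T_\alpha]\subseteq S_\alpha$. Consequently, if an extension of $f$ follows a pair, then so does $f$.

Let $\alpha<\gamma\in I$. A \emph{skeleton} for $f$ at level $\gamma$ consists of a set $X\subseteq T_\gamma$ and an embedding $e$ of $\{x\res\xi:x\in X,\ \alpha\le\xi\le\gamma\}$ into $S\res(\gamma+1)$ such that:
\begin{enumerate}
\item[(S1)] $e$ agrees with $f$ on $X\res\alpha$;
\item[(S2)] $X\res\xi$ and $e[X]\res\xi$ are finite for all $\xi<\gamma$;
\item[(S3)] if $x\in T_\gamma$ and $x\res\xi\in X\res\xi$ for all $\xi<\gamma$, then $x\in X$.
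\end{enumerate}

\begin{proposition}[Extension]\label{ext}
Suppose that $f$ fulfills every member of a countable set $\Gamma$ of generalized promises, and $(X,e)$ is a skeleton for $f$ at level $\gamma$. Then some partial embedding with top level $\gamma$ extends $f\cup e$ and fulfills every member of $\Gamma$.
\end{proposition}

\begin{proof}
Any $x\in T_\gamma\setminus X$ can be added to a skeleton, in one of two ways.

\emph{Case 1:} $x\res\alpha\notin X\res\alpha$. Take any $y\in S_\gamma$ such that $f$ follows $(x,y)$, and send $x\res\xi$ to $y\res\xi$ for $\alpha\le\xi\le\gamma$.

\emph{Case 2:} $x\res\alpha\in X\res\alpha$. By (S2) and (S3) there is a largest $\xi$ with $x\res\xi\in X\res\xi$, and $\xi<\gamma$. Then $e(x\res\xi)$ has some height $\eta<\gamma$. By (S2) and infinite splitting, choose $y\in S_\gamma$ above $e(x\res\xi)$ with $y\res(\eta+1)\notin e[X]\res(\eta+1)$. Map the chain from $x\res(\xi+1)$ to $x$ isomorphically onto the chain from $y\res(\eta+1)$ to $y$.

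In both cases the result is a skeleton. Enlarge the skeleton in $\omega$ steps so that every node of $T_\gamma$ is eventually added. For each $\cU\in\Gamma$, $Y\in\cU(\gamma)$, and finite $t\subseteq T_\gamma\cup S_\gamma$, also reserve one step for the following task. Let $X'$ be the current set of top nodes. Since $Y\res\alpha\in\cU(\alpha)$, there is $v\in Y$ such that $f$ follows $v^*$ and $v\res\alpha$ is disjoint from the finite set $(X'\cup t)\res\alpha$. Add the pairs of $v^*$ by Case 1. The union of $f$ with all of these maps is as required.
\end{proof}

\begin{corollary}\label{finext}
If $f$ fulfills every member of $\Gamma$, $\alpha<\gamma\in I$, and $f$ holds a finite sequence $z$ of pairs in $T_\gamma\times S_\gamma$, then some extension of $f$ with top level $\gamma$ follows $z$ and fulfills every member of $\Gamma$.
\end{corollary}

\begin{proof}
Build a skeleton from $z$ by Case 1 above.
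\end{proof}

Two pairs $(x,y)$ and $(x',y')$ of the same height form a \emph{fork} if $x\ne x'$, $y\ne y'$, and $\Delta(x,x')\le\Delta(y,y')$. Let $\langle\delta_k:k<\omega\rangle$ be an increasing sequence in $I$ with supremum $\gamma$. A \emph{comb} is a sequence of pairs $(x^k,y^k)\in T_\gamma\times S_\gamma$ such that:
\begin{itemize}
\item for $k<k'$, the pairs with indices $k$ and $k'$ have the same restriction to $\delta_k$, and their restrictions to $\delta_{k+1}$ form a fork;
\item $\bigcup_k x^k\res\delta_k\notin T$.
\end{itemize}
Combs play the role of \cite[Lemma 4.6]{Kr}. The second requirement is needed because our embeddings are total.

\begin{lemma}[Following Combs]\label{comb}
Let $f$ have top level $\delta_0$ and fulfill every member of $\Gamma$. Suppose that finitely many combs and finitely many single pairs of height $\gamma$ are given, which lie above distinct nodes of $T_{\delta_0}$ and are followed by $f$. Then some extension of $f$ with top level $\gamma$ follows all of them and fulfills every member of $\Gamma$.
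\end{lemma}

\begin{proof}
Consider one comb. Let $\xi=\Delta(x^k,x^{k+1})$ and $\eta=\Delta(y^k,y^{k+1})$, so that $\delta_k\le\xi\le\eta<\delta_{k+1}$. Send $x^k\res\zeta$ to $y^k\res\zeta$ when $\delta_k\le\zeta\le\xi$ or $\delta_{k+1}\le\zeta\le\gamma$. For $j\in\{k,k+1\}$, map the part of $x^j$ with heights in $[\xi+1,\delta_{k+1}]$ isomorphically onto the part of $y^j$ with heights in $[\eta+1,\delta_{k+1}]$. Doing this for all $k$ gives an embedding with $x^k\mapsto y^k$.

Treat each comb in this way, and each single pair by Case 1 of Proposition \ref{ext}. The result is a skeleton, with (S3) following from the second requirement on combs. Now apply Proposition \ref{ext}.
\end{proof}

\section{The Embedding Forcing}

\begin{definition}
Let $\q=\q(T,S,\cR)$ consist of the pairs $(f,\Gamma)$, where $f$ is a partial embedding and $\Gamma$ is a countable set of generalized promises which $f$ fulfills. Let $(f',\Gamma')\le(f,\Gamma)$ if $f\subseteq f'$ and $\Gamma\subseteq\Gamma'$.
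\end{definition}

Terms defined for $f$ are also applied to $(f,\Gamma)$. Formally, we tag conditions with $(T,S,\cR)$, so that this triple belongs to any model containing $\q$. By Corollary \ref{finext}, $\q$ adds an embedding of $T$ into $S$. The next proposition is the heart of the argument.

\begin{proposition}[Following Triangular Systems]\label{key}
Let $(W,\Phi)$ be a triangular system whose set $\rho$ of $\cR$-coordinates is non-empty. Suppose that $p\in\q$ has top level $\alpha$, that $\bz$ is constant on $W_\alpha$, and that $p$ holds this constant value. Then there are $q\le p$, $w_0\in W$, and a club $C\subseteq I\setminus(\h(w_0)+1)$ such that, whenever $q'\le q$ has top level $\gamma\in C$:
\begin{enumerate}
\item[(a)] for every tuple $a$ of height $\gamma$ above $\rho(w_0)$, there is $w\in W_\gamma$ such that $\rho(w)=a$ and $q'$ follows $\bz(w)$;
\item[(b)] there are $w,w'\in W_\gamma$ such that $q'$ follows both $\bz(w)$ and $\bz(w')$, and $x_i(w)\ne x_i(w')$ for all $i<n$.
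\end{enumerate}
\end{proposition}

\begin{proof}
Choose $w_*$ in the pruned part of $W$, with height $\delta_0\in I$ above $\alpha$, at which the members of $\Phi$ have distinct values. Replace $W$ by $W(w_*)$. By Corollary \ref{finext}, we may assume that $p=(f,\Gamma)$ has top level $\delta_0$ and holds $\bz(w_*)$.

Define $D\subseteq n$ recursively by putting $i\in D$ iff $x_i$ has a support contained in $\rho\cup\{y_j:j\in D,\ j<i\}$. Let $A=n\setminus D$ and $\pi=\rho\cup\{y_j:j\in D\}$. Let $H$ be the set of $S$-coordinates other than $y_0,\ldots,y_{n-1}$.

\underline{Claim 1:} If $i\in A$, then there is no refinement in which $x_i$ depends on $\pi\cup\{y_j:j\in A,\ j\ge i\}$.

\emph{Proof.} Otherwise $x_i$ has a support inside this set, by Lemma \ref{supp}(b). Then (T1) and (T2) fail, so (T3) holds, which means that $i\in D$. $\dashv$

Let $P$ be the derived tree with root $\pi(w_*)$, and fix $a_1\in P$ above the root whose cone is contained in $\pi[W]$. For a generic branch $g$ of $P$ through $a_1$, let $W^g$ be the pruned part of $\{w:\pi(w)\in g\}$. Then $w_*\in W^g$. For $i\in D$, both $x_i$ and $y_i$ are constant on each level of $W^g$. Indeed, this holds on club many levels, and $W^g$ is pruned.

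\underline{Claim 2:} In $V[g]$, every $w\ge w_*$ in $W^g$ has extensions $u,u'\in W^g$ of the same height which differ in every coordinate from $H$, and whose $i$-th pairs form a fork for all $i\in A$.

\emph{Proof.} We use the following remark. If two nodes lie on the same level of a pruned tree, and the values of a coordinate above the first do not form a chain, then the two nodes have extensions on a common level at which that coordinate differs.

The product of the cones $S(y_i(w))$ for $i\in A$ is Suslin in $V[g]$. So we can force over $V[g]$ with this product to get branches $g_i$ such that uncountably many $u\ge w$ in $W^g$ satisfy $y_i(u)\in g_i$ for all $i\in A$. For $i\in A$, let $W^i$ be the pruned part of
$$
\{u\in W^g(w):y_j(u)\in g_j\text{ for all }j\in A\text{ with }j\ge i\}.
$$
These trees contain $w$ and increase with $i$. The tree $W^i$ belongs to the extension of $V[g]$ by the $g_j$ with $j\ge i$. By Claim 1 and Lemma \ref{supp}(d), the values of $x_i$ above a node of $W^i$ never form a chain.

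Start with $u=u'=w$ and go through $A$ in increasing order. At step $i$, extend $u$ and $u'$ inside $W^i$ so that $x_i(u)\ne x_i(u')$. At this point $y_i(u)=y_i(u')$, since both are on $g_i$. Finally, for each $\sigma\in H\cup\{y_i:i\in A\}$, extend inside $W^g$ so that $\sigma(u)\ne\sigma(u')$. This is possible because $S(\sigma(w))$ is Suslin in $V[g]$. The resulting nodes are as required, and this is absolute to $V[g]$. $\dashv$

Working in $V[g]$, apply Claim 2 repeatedly. We get an increasing sequence $\langle\delta_k:k<\omega\rangle$ in $I$ and nodes $w_s\in W^g$ of height $\delta_{|s|}$ for $s\in{}^{<\omega}2$, where $w_\emptyset=w_*$ and $w_{s^\frown0},w_{s^\frown1}$ extend $w_s$ as in the claim. Let $\gamma_*=\sup_k\delta_k$. For $i\in A$, the sequences $\bigcup_kx_i(w_{t\res k})$ for $t\in{}^\omega2$ are pairwise distinct. Since $T_{\gamma_*}$ is countable, we can fix $t$ so that none of these sequences, for $i\in A$, is in $T$. Choose $v_k\in W^g$ of height $\gamma_*$ above $w_{(t\res k)^\frown(1-t(k))}$. For $i\in A$, the $i$-th pairs of the nodes $v_k$ form a comb. For $i\in D$, they are all equal.

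Back in $V$, fix $a_2\ge a_1$ which decides the $\delta_k$, the $v_k$, and level $\gamma_*$ of $W^{\dot g}$. Consider the list of coordinates consisting of the $x_i$ for $i\in A$, the $y_i$ for $i\in A$, and the members of $H$. For $\gamma\ge\gamma_*$, let $\cU(\gamma)$ be the family of all $Y$ such that some $a\ge a_2$ forces that $Y$ is the set of values of this list on level $\gamma$ of $W^{\dot g}$.

Then $\cU$ is a generalized promise. Clause (1) holds by Lemma \ref{basic}(b), and clause (2) holds because $W^{\dot g}$ is pruned. Clause (3) is witnessed by the triangular system $(W,\Phi)$. The family $\cU(\gamma_*)$ has a single member, which contains the pairwise disjoint values of the list at the nodes $v_k$. By Lemma \ref{comb}, there is $f_0\supseteq f$ with top level $\gamma_*$ which follows every $\bz(v_k)$ and fulfills every member of $\Gamma$. So $q_0=(f_0,\Gamma\cup\{\cU\})$ is a condition.

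Let $C_0\subseteq I$ be a club on which, for all $i\in D$, $x_i$ is a function of its support and the conclusion of Lemma \ref{supp}(c) holds. Choose $\gamma_0\in C_0$ above $\gamma_*$ and $\h(a_2)$. Choose $w_0\in W_{\gamma_0}$ which some extension of $a_2$ forces into $W^{\dot g}$. Then $\pi(w_0)\ge a_2$, and for $i\in D$ the $i$-th pair of $w_0$ extends that of $v_0$. By Corollary \ref{finext}, fix $q\le q_0$ with top level $\gamma_0$ which follows these pairs of $w_0$. Let $C=C_0\setminus(\gamma_0+1)$.

To prove (a), let $q'=(f',\Gamma')\le q$ have top level $\gamma\in C$, and let $a$ be given. We define nodes $b_i\in S_\gamma$ above $y_i(w_0)$ by recursion on $i\in D$. Since $\pi[W]$ contains the cone of $a_1$, there is $w\in W_\gamma$ with $\pi(w)\ge\pi(w_0)$, $\rho(w)=a$, and $y_j(w)=b_j$ for all $j<i$ in $D$. The node $x_i(w)$ is determined by $a$ and these $b_j$, because $\gamma\in C_0$. It extends $x_i(w_0)$, because $\gamma_0\in C_0$. Let $b_i=f'(x_i(w))$. Then $b_i$ extends $y_i(w_0)$ by the choice of $q$.

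The tuple formed by $a$ and the $b_i$ is a node of $P$ above $a_2$. Extend it to decide level $\gamma$ of $W^{\dot g}$, and let $Y\in\cU(\gamma)$ be the corresponding set. Since $f'$ fulfills $\cU$, there is a node $w$ on that level such that $f'$ follows its $i$-th pair for all $i\in A$. This node satisfies $\rho(w)=a$ and $y_i(w)=b_i$ for $i\in D$. So $f'$ follows its remaining pairs as well. This proves (a).

For (b), carry out this construction for two disjoint tuples $a$ and $a'$ above $\rho(w_0)$, obtaining $w$ and $w'$. By the definition of fulfillment, we can choose $w'$ so that $x_i(w')\ne x_i(w)$ for all $i\in A$. For $i\in D$ argue by induction. The support of $x_i$ takes disjoint values at $w$ and $w'$, so $x_i(w)\ne x_i(w')$ by Lemma \ref{supp}(c). Since $f'$ is injective, also $y_i(w)\ne y_i(w')$.
\end{proof}

For the rest of the section, let $N$ be a suitable model, $\delta=N\cap\omega_1$, and $\cG$ a family which is adequate for $N$. An \emph{approximation} is a pair $(p,z)$ such that $p\in\q\cap N$, $z\in\cG$, the second entries of $z$ are in $S_\delta$, and $p$ holds $z$. Let $(p',z')\le(p,z)$ if $p'\le p$ and $z'$ extends $z$ as a sequence.

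\begin{lemma}[Meeting Dense Sets]\label{dense}
Let $R\in N$ be a derived tree of $\cR$, let $D\in N$ be dense open in $\q\times R$, and let $c\in R_\delta$. Every approximation $(p,z)$ has an extension $(q,z)$ such that $(q,c\res\xi)\in D$ for some $\xi<\delta$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the top level of $p$ and $n$ the length of $z$. Let $K$ be the set of $(r,u)\in R\otimes(T\otimes S)^n$, with $u$ comparable with $z\res\alpha$, for which there is no $q\le p$ with top level at most $\h(r)$ such that $q$ follows $u$ and $(q,r)\in D$. Then $K\in N$ and $K$ is downwards closed.

If the lemma fails, then by elementarity $K$ contains $(c,z)\res\xi$ for all $\xi<\delta$. As $z$ is good, the projection of $K$ to $u$ is large. By amalgamation there is a triangular system, with a tuple $r$ of $\cR$-coordinates, such that $(r(w),\bz(w))\in K$ for all nodes $w$. Let $q$, $w_0$, and $C$ be given by Proposition \ref{key}.

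Choose $(q',r')\in D$ extending $(q,r(w_0))$. We may assume that the top level of $q'$ is in $C$ and is above $\h(r')$. By Proposition \ref{key}(a), there is $w$ on that level such that $r(w)\ge r'$ and $q'$ follows $\bz(w)$. Then $q'$ witnesses that $(r(w),\bz(w))\notin K$, which is a contradiction.
\end{proof}

A \emph{candidate} for a generalized promise $\cU\in N$ with base level $\beta$ is a countable set $Y$ of limit tuples of $\cU$, with $S$-entries in $S_\delta$, such that $Y\res\xi\in\cU(\xi)$ for all $\xi\in[\beta,\delta)$. Every member of $\cU(\delta)$ is a candidate.

\begin{lemma}[Adding Pairs]\label{pairs}
Let $(p,z)$ be an approximation, where $p=(f,\Gamma)$.
\begin{enumerate}
\item[(a)] For any $x\in\overline T_\delta$, there is $(p',z')\le(p,z)$ such that $x$ occurs in $z'$.
\item[(b)] If $Y$ is a candidate for some $\cU\in\Gamma$ and $t$ is a finite set of entries of tuples in $Y$, then there is $v\in Y$ disjoint from $t$ such that $(p,z^\frown v^*)$ is an approximation.
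\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume that $x$ does not occur in $z$. Apply Corollary \ref{finext} in $N$ to extend $p$ to some $p'=(f',\Gamma)$ which follows $z$ and whose top level $\alpha'$ separates $x$ from the first entries of $z$. There are infinitely many $y\in S_\delta$ above $f'(x\res\alpha')$, and none of them occurs in $z$. Apply (A1).

(b) Let $\alpha$ be the top level of $p$ and $n$ the length of $z$. Since $f$ fulfills $\cU$, we can choose $v^0,\ldots,v^n\in Y$ whose matched parts are followed by $f$ and whose restrictions to $\alpha$ are pairwise disjoint and avoid $z\res\alpha$ and $t\res\alpha$. Apply (A2).
\end{proof}

\begin{thm}[Building Master Conditions]\label{master}
Let $(p,z)$ be an approximation. Suppose that we are given countably many sets of approximations which are dense below $(p,z)$, a countable set $\mathcal B\subseteq\overline T_\delta$, and a countable set $\mathcal Y$ of pairs $(\cU,Y)$ where $Y$ is a candidate for $\cU$. Then there is a descending sequence of approximations $(p_m,z_m)$, starting with $(p,z)$, which meets the given dense sets and has the following properties. Here $p_m=(f_m,\Gamma_m)$, and $e$ is the set of pairs occurring in some $z_m$.
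\begin{enumerate}
\item The $p_m$ meet every dense open subset of $\q$ in $N$.
\item $e$ is an injection into $S_\delta$ whose domain contains $\mathcal B$, and each $f_m$ follows each pair in $e$.
\item If $(\cU,Y)\in\mathcal Y$ and $\cU\in\bigcup_m\Gamma_m$, then for every finite $t$ there is $v\in Y$ disjoint from $t$ such that the pairs of $v^*$ are in $e$.
\end{enumerate}
Moreover, suppose that a descending sequence $\langle p_m:m<\omega\rangle$ in $\q\cap N$ and a map $e$ satisfy (1)--(3), where $T_\delta\subseteq\mathcal B$ and $\mathcal Y$ contains all $(\cU,Y)$ with $\cU\in N$ and $Y\in\cU(\delta)$. Then
$$
q=\Big(\bigcup_mf_m\cup(e\res T_\delta),\ \bigcup_m\Gamma_m\Big)
$$
is a lower bound of the $p_m$ and a total master condition for $N$, with top level $\delta$.
\end{thm}

\begin{proof}
Each requirement amounts to meeting countably many dense sets of approximations. For (1), apply Lemma \ref{dense} to sets of the form $D\times R$. For (2), use Lemma \ref{pairs}(a). For (3), fix $\cU$, $Y$, and a finite set $t$ of entries of $Y$. By Lemma \ref{pairs}(b), densely many approximations either include the pairs of a suitable $v^*$ or have no extension in which $\cU$ appears.

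For the last statement, the top levels $\alpha_m$ of the $p_m$ are cofinal in $\delta$ by (1). Let $s\in T\res\delta$ and $x\in T_\delta$. For large $m$,
$$
s<x\iff s\le x\res\alpha_m\iff f_m(s)\le e(x)\res\alpha_m\iff f_m(s)<e(x).
$$
So the first component of $q$ is a partial embedding. By (3) it fulfills every member of $\bigcup_m\Gamma_m$.
\end{proof}

By Proposition \ref{adequate}, an adequate family always exists. Starting from $(p,\emptyset)$, we get the following.

\begin{corollary}\label{proper}
Every $p\in\q\cap N$ extends to a total master condition for $N$ with top level $N\cap\omega_1$. In particular, $\q$ is totally proper.
\end{corollary}

\section{Preserving Suslin and Aronszajn Trees}

In this section, approximations are taken with respect to the family of all good matchings.

\begin{thm}\label{suslin}
$\q$ forces that $\cR$ is a free family.
\end{thm}

\begin{proof}
Let $R$ be a derived tree of $\cR$, let $\dot E$ be a name for a dense open subset of $R$, and let $p\in\q$. Take a suitable $N$ and let $\delta=N\cap\omega_1$. The set of $(q,r)$ such that $q\Vdash r\in\dot E$ is dense open in $\q\times R$. So by Lemma \ref{dense}, for each $c\in R_\delta$ the approximations $(q,z)$ with $q\Vdash c\in\dot E$ are dense. Theorem \ref{master} gives an extension of $p$ which forces $R_\delta\subseteq\dot E$. Now apply Lemma \ref{basic}(a).
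\end{proof}

\begin{thm}\label{aron}
$\q$ forces that $T$ is Aronszajn.
\end{thm}

\begin{proof}
Suppose that $p_0$ forces that $\dot b$ is a cofinal branch of $T$. Take a suitable $N$ and let $\delta=N\cap\omega_1$. By Theorem \ref{master}, it suffices to show that for each $c\in T_\delta$, the approximations which force $c\notin\dot b$ are dense below $(p_0,\emptyset)$.

Suppose that $(p,z)\le(p_0,\emptyset)$ has no such extension. By Lemma \ref{pairs}(a), we may assume that $c$ is the first entry of the $i$-th pair of $z$. Let $\alpha$ be the top level of $p$. Let $K$ be the set of $u$ comparable with $z\res\alpha$ for which no $q\le p$ with top level at most $\h(u)$ both follows $u$ and forces that the first entry of the $i$-th pair of $u$ is not in $\dot b$. Then $K\in N$ is downwards closed and contains all proper restrictions of $z$. So $K$ is large. Fix a triangular system mapping into $K$, adding an $\cR$-coordinate by amalgamation if necessary. Let $q$ and $C$ be given by Proposition \ref{key}.

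Take a suitable $N'$ containing $q$, $C$, and $\dot b$, and let $\gamma=N'\cap\omega_1$. Then $\gamma\in C$. Let $q'\le q$ be a total master condition for $N'$ with top level $\gamma$. It decides $\dot b\cap(T\res\gamma)$. Let $w$ and $w'$ be as in Proposition \ref{key}(b). The nodes $x_i(w)$ and $x_i(w')$ differ below $\gamma$, so $q'$ forces that one of them is not in $\dot b$. This contradicts $\bz(w),\bz(w')\in K$.
\end{proof}

\section{Properties Needed for the Iteration}

We first check the $\omega_2$-p.i.c.\ of \cite[Chapter VIII, Section 2]{Sh}, following the pattern of \cite[Proposition 10.4]{Kr}. Under \textsf{CH}, a countable support iteration of length at most $\omega_2$ of forcings with this property is $\omega_2$-c.c.

\begin{proposition}\label{pic}
Suppose that $N$ and $N'$ are suitable models containing $\q$, and $h:N\to N'$ is an isomorphism which is the identity on $N\cap N'$. For every $p\in\q\cap N$, there is $q\le p,h(p)$ which is generic for both models and forces that $h[\dot G\cap N]=\dot G\cap N'$. Hence $\q$ has the $\omega_2$-p.i.c.
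\end{proposition}

\begin{proof}
The two models have the same intersection $\delta$ with $\omega_1$, and $h$ fixes hereditarily countable sets. So for a generalized promise $\cU\in N$, $h(\cU)$ is a generalized promise which agrees with $\cU$ below $\delta$. Every member of $h(\cU)(\delta)$ is therefore a candidate for $\cU$.

Apply Theorem \ref{master} with $\mathcal B=T_\delta$ and with $\mathcal Y$ consisting of the pairs $(\cU,Y)$ where $Y\in\cU(\delta)\cup h(\cU)(\delta)$. We get a lower bound $(f,\Sigma)$ of the $p_m$ such that $f$ also fulfills every member of $h[\Sigma]$. Then $q=(f,\Sigma\cup h[\Sigma])$ extends every $p_m$ and every $h(p_m)$. These sequences generate generic filters over $N$ and $N'$ respectively, so $q$ is as required.
\end{proof}

To avoid adding reals, we use two notions from \cite{EN}. A \emph{tower} is a continuous increasing sequence $\langle N_\beta:\beta\le\alpha\rangle$ of suitable models such that $\langle N_\xi:\xi\le\beta\rangle\in N_{\beta+1}$ for all $\beta<\alpha$.

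\begin{definition}
A forcing $Q$ is \emph{weakly $\alpha$-proper} if for every tower $\langle N_\beta:\beta\le\alpha\rangle$ with $Q\in N_0$, every $p\in Q\cap N_0$ has an extension which forces that $\{\beta\le\alpha:\dot G\text{ is }N_\beta\text{-generic}\}$ has order type $\alpha+1$.
\end{definition}

\begin{definition}
Let $P$ be totally proper and let $\dot Q$ be a $P$-name for a forcing. Then $\dot Q$ is \emph{2-complete for $P$} if the following holds. Suppose that $N_0\in N_1\in N_2$ are suitable, $P,\dot Q\in N_0$, $\bar G\in N_1$ is an $N_0$-generic filter on $P\cap N_0$ with a lower bound, and $\dot q\in N_0$ names a condition in $\dot Q$. Then there is a sequence $\langle\dot q_m:m<\omega\rangle$ of names from $N_0$ such that any lower bound of $\bar G$ which is generic for $N_1$ and $N_2$ forces that the $\dot q_m$ descend from $\dot q$, generate an $N_0[\dot G]$-generic filter, and have a lower bound.
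\end{definition}

\begin{thm}[Eisworth and Nyikos \cite{EN}]\label{ENthm}
Let $\langle P_i,\dot Q_j:i\le\beta,\ j<\beta\rangle$ be a countable support iteration. Suppose that each $\dot Q_j$ is 2-complete for $P_j$ and is forced to be totally proper and weakly $\alpha$-proper for all $\alpha<\omega_1$. Then $P_\beta$ is totally proper.
\end{thm}

The restriction of a good matching to a smaller model need not be good. The reason for working with general adequate families is that they are closed under ultrafilter limits.

\begin{proposition}\label{weak}
$\q$ is weakly $\alpha$-proper for all $\alpha<\omega_1$.
\end{proposition}

\begin{proof}
Fix a tower $\langle N_\beta:\beta\le\alpha\rangle$, and let $\delta_\beta=N_\beta\cap\omega_1$. Fix a non-principal ultrafilter $\mathcal V$ on $\omega$. For $\beta>0$, let $o(\beta)$ be the last power of $\omega$ in the Cantor normal form of $\beta$. For each limit $\beta$ choose an increasing sequence $\langle\beta_m:m<\omega\rangle$ of non-zero ordinals, cofinal in $\beta$, such that $\sum_{m\in J}o(\beta_m)=o(\beta)$ for all infinite $J\subseteq\omega$. For instance, write $\beta=\beta'+\omega^\varepsilon$ with $\omega^\varepsilon=o(\beta)$. Take $\beta_m=\beta'+\omega^{\varepsilon-1}(m+1)$ if $\varepsilon$ is a successor, and $\beta_m=\beta'+\omega^{\varepsilon_m}$ with $\varepsilon_m$ increasing to $\varepsilon$ otherwise.

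We define families $\cG_\beta$ which are adequate for $N_\beta$. If $\beta$ is not a limit, let $\cG_\beta$ consist of all matchings which are good for $N_\beta$. If $\beta$ is a limit, let $\cG_\beta$ consist of the $\delta_\beta$-matchings $z$ such that
$$
\{m:z\res\delta_{\beta_m}\in\cG_{\beta_m}\}\in\mathcal V.
$$
Such a $z$ is good for $N_\beta$, since each $K\in N_\beta$ is in $N_{\beta_m}$ for all large $m$. Given an instance of (A1) or (A2), its restriction to $\delta_{\beta_m}$ is an instance for $\cG_{\beta_m}$ for $\mathcal V$-most $m$. There are only finitely many choices of $k$, so a single $k$ works for $\mathcal V$-most $m$. Hence $\cG_\beta$ is adequate.

\underline{Claim:} Let $\xi<\beta\le\alpha$, and let $(p,z)$ be an approximation for $N_\beta$ and $\cG_\beta$ whose first entries are in $T$. Then there are $q\le p$ with top level $\delta_\beta$ which follows $z$, and a set $B\subseteq(\xi,\beta]$ which contains $\beta$ and has order type at least $o(\beta)$, such that $q$ is a total master condition for $N_\eta$ for all $\eta\in B$.

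\emph{Proof.} We use induction on $\beta$. The successor case is immediate from Theorem \ref{master}. Let $\beta$ be a limit. For $k<\omega$, let $E_k$ be the set of approximations $(p',z')$ such that, for some $m>k$ with $\beta_{m-1}\ge\xi$, $p'$ is a total master condition for $N_\eta$ for all $\eta$ in a subset of $(\beta_{m-1},\beta_m]$ of order type at least $o(\beta_m)$.

Each $E_k$ is dense. Given $(p',z')$, choose a large $m$ with $p'\in N_{\beta_m}$ and $z'\res\delta_{\beta_m}\in\cG_{\beta_m}$. Apply the inductive hypothesis to $(p',z'\res\delta_{\beta_m})$ and $\beta_{m-1}<\beta_m$. By elementarity, a condition with the stated properties exists in $N_{\beta_m+1}\subseteq N_\beta$, and it holds $z'$. Now apply Theorem \ref{master} to the sets $E_k$. Infinitely many $m$ are used, so the order types add up to $o(\beta)$. $\dashv$

Let $p\in\q\cap N_0$, and extend it to a total master condition for $N_0$. Write $\alpha$ as a finite non-increasing sum of powers of $\omega$. Apply the claim with $z=\emptyset$ to each pair of consecutive partial sums in turn, always choosing the current condition in the next model of the tower. The final condition is generic for a set of models of order type $\alpha+1$.
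\end{proof}

\begin{proposition}\label{complete}
Suppose that $P$ is totally proper, $S$ is a tree in the ground model, and $P$ forces that $\dot T$, $S$, and $\dot\cR$ satisfy the assumptions of Section 3. Then $\q(\dot T,S,\dot\cR)$ is 2-complete for $P$.
\end{proposition}

\begin{proof}
Let $N_0$, $N_1$, $\bar G$, and $\dot q$ be given, and let $\delta=N_0\cap\omega_1$. Let $G$ be a generic filter containing a lower bound of $\bar G$. In $V[G]$, apply Theorem \ref{master} to $N_0[G]$ and $(\dot q^G,\emptyset)$. Take $\mathcal B=\overline T_\delta\cap N_1$, and let $\mathcal Y$ consist of all $(\cU,Y)$ such that $\cU\in N_0[G]$ and $Y\in N_1$ is a candidate for $\cU$. We get conditions $p_m=(f_m,\Gamma_m)$ and a map $e$. Choose names $\dot q_m\in N_0$ for the $p_m$. As $P$ is totally proper, $e$ and the sequence $\langle\dot q_m:m<\omega\rangle$ are in $V$.

Now let $G^*$ be any generic filter containing a lower bound of $\bar G$ which is $N_1$-generic. Every statement about names in $N_0$ is decided by a member of $\bar G$. So in $V[G^*]$ the names $\dot q_m$ again give a descending $N_0[G^*]$-generic sequence starting from $\dot q^{G^*}$, with the same maps $f_m$. The tree $T\res\delta$ is unchanged. For each name in $N_0$ for a generalized promise, its values below $\delta$ and its membership in each $\Gamma_m$ are unchanged. The level $S_\delta$ is also unchanged, since $S\in V$. Thus (1)--(3) of Theorem \ref{master} hold in $V[G^*]$ for the same $e$, the same $\mathcal B$, and all candidates in $N_1$.

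In $V[G^*]$, the level $T_\delta$ and the families $\cU(\delta)$ for $\cU\in N_0[G^*]$ belong to $N_1[G^*]$. They are hereditarily countable, so they lie in $N_1[G^*]\cap V=N_1$ and are subsets of $N_1$. By the last statement of Theorem \ref{master}, the sequence has a lower bound.
\end{proof}

\section{The Consistency Result}

It remains to prepare the tree $U$ and to iterate. The preparation is a version of Jech's forcing for adding a Suslin tree, carried out over a Kurepa tree.

\begin{lemma}\label{prep}
It is consistent with \textsf{GCH} that there is a normal Aronszajn tree $U$ with downwards closed, normal, infinitely splitting subtrees $S^k$ for $k<\omega_2$ which form a free family.
\end{lemma}

\begin{proof}
Work in $L$, and fix a pruned downwards closed Kurepa tree $K\subseteq{}^{<\omega_1}2$. A condition is a non-empty countable downwards closed set $u\subseteq K\otimes{}^{<\omega_1}\omega$ with a top level $\alpha$ such that, for all $(t,s)\in u$:
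\begin{itemize}
\item if $\h(t)<\alpha$, $t'$ is an immediate successor of $t$ in $K$, and $n<\omega$, then $(t',s^\frown n)\in u$;
\item if $t\subseteq t'\in K$ and $\h(t')\le\alpha$, then some $(t',s')\in u$ extends $(t,s)$.
\end{itemize}
Conditions are ordered by end-extension.

Let $u$ be the union of a strictly descending $\omega$-sequence of conditions, and let $\delta$ be its height. For each $a\in u$ and each $t'\in K_\delta$ above the first entry of $a$, choose a cofinal branch of $u$ through $a$ whose first entries lie below $t'$. Adding the unions of these branches gives a lower bound. So the forcing is $\sigma$-closed. It has size $\omega_1$, and hence preserves cardinals and \textsf{GCH}.

Let $U$ be the generic tree, identifying $2\times\omega$ with $\omega$. For a cofinal branch $b$ of $K$ in $L$, let $S^b=\{(t,s)\in U:t\in b\}$. These trees are normal and infinitely splitting.

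To see that they form a free family, let $\dot E$ name a dense open subset of $\bigotimes_{i<n}S^{b_i}(a_i)$, where the pairs $(b_i,a_i)$ are distinct. Below any given condition, build a descending sequence which is generic over a suitable $N$. Let $u$ be its union and $\delta=N\cap\omega_1$. The sequence decides the part of $\dot E$ below level $\delta$ to be a dense open subset $E$ of the product below level $\delta$.

Choose the countably many branches above by simultaneous recursion, so that any $n$ distinct ones which together form a branch of the product meet $E$. There are countably many such requirements, and each can be met by extending finitely many of the nodes chosen so far. Distinct $b_i$ differ below $\delta$, so every node of the product on level $\delta$ consists of $n$ distinct nodes of $U$. Hence the resulting condition forces that $\dot E$ contains level $\delta$, and the product is Suslin.

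A cofinal branch of $U$ would project to a cofinal branch $b$ of $K$. Since $\sigma$-closed forcing adds no cofinal branches to $\omega_1$-trees, $b$ would be in $L$, contradicting that $S^b$ is Suslin. So $U$ is Aronszajn. Finally, enumerate the trees $S^b$ in order type $\omega_2$.
\end{proof}

We need two more preservation theorems. The first part below is due to Abraham and Shelah \cite{AS2} and to Miyamoto \cite{Mi}. The second is the case $n=2$ of \cite[Theorem 3.1]{Kr}.

\begin{thm}\label{pres}
Consider a countable support iteration of proper forcings.
\begin{enumerate}
\item[(a)] If $R$ is a Suslin tree and every iterand is forced to keep $R$ Suslin, then $R$ is Suslin after the iteration.
\item[(b)] If $U$ is a normal Aronszajn tree and every iterand is forced to keep $U$ Aronszajn, then $U$ is Aronszajn after the iteration.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of the Main Theorem]
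Start in the model of Lemma \ref{prep}. We define a countable support iteration $\langle\p_i,\dot\q_j:i\le\omega_2,\ j<\omega_2\rangle$, maintaining that:
\begin{enumerate}
\item $\p_j$ is totally proper;
\item $\p_j$ forces that $\{S^k:j\le k<\omega_2\}$ is a free family;
\item $\p_j$ forces that $U$ is Aronszajn.
\end{enumerate}
At stage $j$, a bookkeeping function provides a name for a tree with underlying set $\omega_1$. Let $\dot T^j$ name a normal Aronszajn tree into which $U$ embeds, and into which the given tree also embeds if it is Aronszajn. Let $\dot\q_j$ name
$$
\q(\dot T^j,S^j,\{S^k:j<k<\omega_2\}).
$$

Statement (1) is maintained by Theorem \ref{ENthm}, whose hypotheses hold by Corollary \ref{proper} and Propositions \ref{weak} and \ref{complete}. At successor stages, (2) follows from Theorem \ref{suslin}, and (3) follows from Theorem \ref{aron} because $U$ embeds into $\dot T^j$. At a limit stage $j$, every earlier iterand keeps $U$ Aronszajn and keeps each derived tree of $\{S^k:k\ge j\}$ Suslin. So (2) and (3) follow from Theorem \ref{pres}.

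By Proposition \ref{pic}, the iteration is $\omega_2$-c.c. Under \textsf{CH} each iterand has size at most $2^{\omega_1}$. By the usual induction, each $\p_j$ has a dense subset of size at most $\omega_2$ and forces $2^{\omega_1}=\omega_2$. Thus cardinals and \textsf{GCH} are preserved, and every subset of $\omega_1$ in the final model appears at some stage before $\omega_2$. So the bookkeeping can be arranged to treat every tree on $\omega_1$ in the final model.

In the final model, $U$ is Aronszajn by (3). Any Aronszajn tree has a copy on $\omega_1$ which is treated at some stage $j$, and this copy is Aronszajn at that stage as well. It embeds into $T^j$, and $\q_j$ adds an embedding of $T^j$ into $S^j\subseteq U$.
\end{proof}

The tree $U$ is not special. A specializing function would appear at an intermediate stage, where $U$ still has Suslin subtrees. This suggests the following problem.

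\begin{question}
Is it consistent with \textsf{CH} that there is a universal Aronszajn tree which is special?
\end{question}

\end{document}
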